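# Viscosity solutions of Bellman–Isaacs equations for stochastic evolution equations with unbounded drift and noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove comparison, existence and uniqueness for viscosity solutions of the fully nonlinear, possibly degenerate Bellman–Isaacs equation of a controlled stochastic evolution equation. The semigroup is an arbitrary $C_0$-semigroup, and neither the drift nor the noise need take values in the state space. We assume the integrable Lipschitz bounds under which the state equation is solved by Picard iteration. We also assume a compactness condition in the control, which is automatic if the control set or the semigroup is compact. The results cover multiplicative space-time white noise, parabolic boundary control, quasilinear equations with gradient noise, and nonlinear Volterra equations with rough kernels. In each case the control may enter the diffusion.

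## 1. Introduction

Let $\mathcal A$ generate a $C_0$-semigroup $S$ on a Hilbert space $H$. Consider the controlled equation and cost

$$dX_t=(\mathcal AX_t+B(X_t,a_t))\,dt+\Sigma(X_t,a_t)\,dW_t,\qquad \mathbb E\Big[\int_s^T\ell(X_t,a_t)\,dt+g(X_T)\Big].\tag{1.1}$$

The state equation is well posed if $S_\tau B$ is Lipschitz with a constant $k_1(\tau)\in L^1(0,1)$, and $S_\tau\Sigma$ is Lipschitz in Hilbert–Schmidt norm with a constant $k_2(\tau)\in L^2(0,1)$. We ask whether the Hamilton–Jacobi–Bellman equation determines the value function in this generality.

### Previous results

- Lions [L] treated second-order equations without unbounded terms. Ishii [I] treated equations whose unbounded term is the subdifferential of a convex function.
- The theory of $B$-continuous solutions [CL, Sw], presented in [FGS, Chapter 3], allows an unbounded generator. It requires the noise to be Lipschitz with respect to a negative norm. Stannat and Wessels [SW, Remark 4.3] point out that this excludes even $\Sigma(x)=x$ for the heat equation.
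- Zhou [Z] and Tang and Zhou [TZ] removed that requirement for Bellman equations. They use a contraction semigroup, an $H$-valued drift and Hilbert–Schmidt noise, so $k_1$ and $k_2$ are bounded.
- Unbounded drift and noise have been treated under particular parabolic structures. Gozzi, Rouy and Święch [GRS] studied stationary Bellman–Isaacs equations with a self-adjoint generator, including boundary control. Gozzi and Święch [GS] studied the Zakai equation.
- Mild solution methods [FT, FGS] allow singular noise but need a semilinear Bellman equation, so the diffusion cannot be controlled.
- For Volterra equations with singular kernels, Gasteratos and Pannier [GP] treated the linear Kolmogorov equation. Bolli and de Feo [BF] solved the Bellman equation for linear dynamics with additive noise and completely monotone kernels, using a smoothing property.

### What is new

Theorem B below answers the question positively for every $C_0$-semigroup and all $k_1\in L^1$, $k_2\in L^2$, under a compactness condition in the control. It also covers Isaacs equations. It needs no self-adjointness, analyticity, contractivity or nondegeneracy, and no continuity of the coefficients in a weaker norm. To my knowledge it is the first comparison theorem for this class. It also appears to give the first uniqueness theorem for the Bellman equation of a nonlinear rough Volterra equation with controlled diffusion.

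Theorem B follows from a more general result, Theorem A, which also covers quasilinear SPDEs. There are two main ideas.

1. In the Lyapunov norm $|x|^2=\int_0^\infty e^{-\lambda\tau}|S_\tau x|_H^2\,d\tau$, every semigroup dissipates the full $H$-norm. For large $\lambda$ this dissipation dominates the unbounded drift and noise.
2. The sup-convolution of a subsolution, restricted to a finite-dimensional space, is a subsolution for *any* finite-dimensional model of the dynamics. The only price is a running cost measuring the defect of the model (Proposition 5.1). No infinite-dimensional Crandall–Ishii lemma is needed.

The definition of solution combines Ishii's relaxed Hamiltonian [I] with a perturbation in the spirit of Tataru [T]. The moving quadratic perturbation and its use in the Borwein–Preiss principle [BP] are adapted from [Z, TZ]. Finite-dimensional approximation has been used in other uniqueness proofs, for example [L, CGRR].

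The coefficients here are autonomous and globally Lipschitz. Our compactness condition involves the drift as well as the noise, so the hypotheses do not contain all those of [FGS, TZ]. Sub- and supersolutions must be semicontinuous in the Lyapunov norm. We prove that the value function is continuous in that norm.

## 2. Setting and results

All Hilbert spaces are real and separable. We write $\mathcal L_2$ for the Hilbert–Schmidt operators, $\|\cdot\|$ for their norm, and $K$ for constants that may change from line to line.

Let $W$ be a cylindrical Wiener process on a Hilbert space $\Xi$. Let $U=U_1\times U_2$ be a product of Polish spaces. The *Bellman case* is the case where $U_2$ is a point. A control on $[s,T]$ is a $U$-valued process, progressively measurable for the augmented filtration of $W-W_s$.

A function $\varphi$ on a Hilbert space is *quadratically continuous* if for every $\varepsilon>0$ there is $K_\varepsilon$ such that

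$$|\varphi(y)-\varphi(y')|\le\varepsilon(1+|y|^2)+K_\varepsilon|y-y'|^2 .$$

This includes uniformly continuous functions, and functions satisfying $|\varphi(y)-\varphi(y')|\le K(1+|y|+|y'|)|y-y'|$.

### 2.1. The abstract equation

Let $A$ generate a $C_0$-semigroup $S$ on a Hilbert space $E$, and let $C:D(A)\to Y$ be a linear map into a Hilbert space $Y$. It need not be closable.

**(H1)** For some $\lambda\ge0$ and all $x\in D(A)$,
$$2\langle Ax,x\rangle+|Cx|^2\le\lambda|x|^2,\qquad |x|\le K|Cx| .$$

Thus $C$ is bounded for the graph norm, and $e^{-\lambda t}|S_tx|^2$ is nonincreasing. Let $F$ be the completion of $E$ in the Hilbertian norm

$$|f|_F=\sup\{\langle f,x\rangle:\ x\in D(A),\ |Cx|\le1\}.$$

The pairing extends to $F\times D(A)$, with $|\langle f,x\rangle|\le|f|_F|Cx|$.

**(H2)** The maps $b:Y\times U\to F$ and $\sigma:Y\times U\to\mathcal L_2(\Xi,E)$ are continuous and bounded on $\{0\}\times U$. They are Lipschitz in $y$, uniformly in $a$, with respective constants $L_1,L_2$ satisfying $2L_1+L_2^2<1$.

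**(H3)** For each $y\in Y$ and $\varepsilon>0$ there is a finite-dimensional space $E'\subset E$ such that, for all $a$, $b(y,a)$ is within $\varepsilon$ of $E'$ in $F$, and $\sigma(y,a)$ is within $\varepsilon$ of $\mathcal L_2(\Xi,E')$.

**(H4)** The cost $\ell:Y\times U\to\mathbb R$ is continuous, bounded on $\{0\}\times U$, and quadratically continuous in $y$, uniformly in $a$.

Condition (H3) is automatic if $U$ is compact. Put $\nu=(1-2L_1-L_2^2)/2$ and $K_*=1+4/\nu$. Young's inequality gives

$$-p^2+2p(L_1p+e)+(L_2p+e)^2\le-\nu p^2+K_*e^2\qquad(p,e\ge0).\tag{2.1}$$

We now define the solution of

$$dX_t=(AX_t+b(CX_t,a_t))\,dt+\sigma(CX_t,a_t)\,dW_t,\qquad X_s=x.\tag{2.2}$$

By *data* we mean a triple $(x,f,G)$, where $x\in E$ and $f,G$ are square-integrable progressive processes in $F$ and $\mathcal L_2(\Xi,E)$. Data are *regular* if the same holds with $D(A)$ in place of $E$ and $F$. For regular data, put

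$$X_t=S_{t-s}x+\int_s^tS_{t-\tau}f_\tau\,d\tau+\int_s^tS_{t-\tau}G_\tau\,dW_\tau,\qquad y_t=CX_t.\tag{2.3}$$

Itô's formula and (H1) give

$$e^{-\lambda t}\mathbb E|X_t|^2+\mathbb E\int_s^te^{-\lambda\tau}|y|^2d\tau\le e^{-\lambda s}|x|^2+\mathbb E\int_s^te^{-\lambda\tau}\big(2|f|_F|y|+\|G\|^2\big)d\tau.\tag{2.4}$$

By density, the *state* $X$ and the *output* $y$ extend continuously to all data, and (2.4) persists. A solution of (2.2) is a state whose data are $(x,b(y,a),\sigma(y,a))$, where $y$ is its own output.

The Picard map sends $y'$ to the output of $(x,b(y',a),\sigma(y',a))$. By (2.4), its squared Lipschitz constant in $L^2(e^{-\lambda t}dt\,d\mathbb P)$ is at most $(L_1+L_2^2)/(1-L_1)<1$. So (2.2) has a unique solution.

Suppose two sets of data and their outputs satisfy
$$|f-f'|_F\le L_1|y-y'|+e,\qquad \|G-G'\|\le L_2|y-y'|+e$$
for a process $e\ge0$. Then (2.1) and (2.4) give

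$$\sup_t\mathbb E|X_t-X'_t|^2+\mathbb E\int_s^T|y-y'|^2dt\le K\Big(|x-x'|^2+\mathbb E\int_s^Te^2dt\Big).\tag{2.5}$$

Comparing with the zero data, we see that solutions of (2.2) satisfy, uniformly in the control,

$$\sup_t\mathbb E|X_t|^2+\mathbb E\int_s^T|y_t|^2dt\le K(1+|x|^2).\tag{2.6}$$

### 2.2. Viscosity solutions

A *cylinder based at* $(t_0,x_0)$ is a set $Q=[t_0,t_1]\times\overline B(x_0,\varrho)$ with $0<t_0<t_1<T$ and $\varrho>0$. Let $\partial Q$ consist of its points with $t=t_1$ or $|x-x_0|=\varrho$. Let $Q_A$ consist of its points with $x\in D(A)$.

A *test function* on $Q$ is a function $\phi\in C^{1,2}(Q)$ such that $\phi$ and $D^2\phi$ are bounded and

$$|\langle f,D\phi(t,x)\rangle|\le K(1+|Cx|)\,|f|_F\qquad(f\in E,\ (t,x)\in Q_A).$$

The pairing then extends to $f\in F$. On $Q_A$ define

$$\mathcal L^a\phi=\phi_t+\langle Ax+b(Cx,a),D\phi\rangle+\tfrac12\operatorname{tr}\big(\sigma(Cx,a)^*D^2\phi\,\sigma(Cx,a)\big),$$

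$$\mathcal G\phi=\inf_{a_1}\sup_{a_2}\{\mathcal L^a\phi+\ell(Cx,a)\}.$$

The Bellman–Isaacs equation is $\mathcal Gu=0$. For $z\in E$ and $t\ge t_0$, put

$$\rho_{t_0,z}(t,x)=e^{-\lambda t}|x-S_{t-t_0}z|^2,\qquad \Gamma(y)=\sup_a\big(|b(y,a)|_F^2+\|\sigma(y,a)\|^2\big)\le K(1+|y|^2).$$

If $z\in D(A)$, then $\rho_{t_0,z}$ is a test function. Writing $h=x-S_{t-t_0}z$, we get from (H1)

$$\mathcal L^a\rho_{t_0,z}\le e^{-\lambda t}\big(-|Ch|^2+2|b|_F|Ch|+\|\sigma\|^2\big)\le\Gamma(Cx).\tag{2.7}$$

**Definition.** Let $u:(0,T)\times E\to\mathbb R$ be upper semicontinuous and bounded on cylinders. It is a *subsolution* if the following holds. Whenever $\phi$ is a test function on a cylinder $Q$ based at $(t_0,x_0)$, $\delta\ge0$, $z\in E$, and $u-\phi-\delta\rho_{t_0,z}$ attains its maximum over $Q$ at $(t_0,x_0)$, we have

$$\limsup_{Q_A\ni(t,x)\to(t_0,x_0)}\big[\mathcal G\phi(t,x)+\delta\Gamma(Cx)\big]\ge0 .$$

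A *supersolution* $v$ is defined symmetrically: it is lower semicontinuous, and minima of $v-\phi+\delta\rho_{t_0,z}$ give $\liminf[\mathcal G\phi-\delta\Gamma]\le0$. A *solution* is both.

Proposition 6.1 shows that this notion is consistent with the classical one. All arguments for subsolutions below apply symmetrically to supersolutions.

Let $\mathcal M(s,x,T)$ be the closure, in the quadratic Wasserstein distance, of the set of laws of $X_T$ over all controls in (2.2). For $g:E\to\mathbb R$, put

$$\mathcal I(s,x;a)=\mathbb E\Big[\int_s^T\ell(y_t,a_t)\,dt+g(X_T)\Big].$$

**Theorem A.** *Assume (H1)–(H4).*

*(i) Let $u$ be a subsolution and $v$ a supersolution. Suppose they are respectively upper and lower semicontinuous on $(0,T]\times E$, and that $|u|+|v|\le K(1+|x|^2)$. Then, for $0<s<T$ and $x\in E$,*

$$(u-v)(s,x)\le\max_{\mu\in\mathcal M(s,x,T)}\int(u-v)(T,\cdot)\,d\mu.\tag{2.8}$$

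*In particular, $u(T,\cdot)\le v(T,\cdot)$ implies $u\le v$.*

*(ii) For every quadratically continuous $g$ on $E$, there is a unique solution $V\in C([0,T]\times E)$ of quadratic growth with $V(T,\cdot)=g$. It satisfies $\inf_a\mathcal I\le V\le\sup_a\mathcal I$. In the Bellman case, $V=\inf_a\mathcal I$.*

### 2.3. Arbitrary semigroups

Return to (1.1). Let $H_{-1}$ be the extrapolation space of $\mathcal A$, and extend $S$ to it. Let $B:H\times U\to H_{-1}$ and $\Sigma:H\times U\to\mathcal L(\Xi,H_{-1})$. Write $\|\cdot\|_H$ for the norm of $\mathcal L_2(\Xi,H)$.

**(M1)** For $\tau>0$, the maps $S_\tau B$ and $S_\tau\Sigma$ are continuous into $H$ and $\mathcal L_2(\Xi,H)$. There are finite-valued $k_1\in L^1(0,1)$ and $k_2\in L^2(0,1)$ such that, for $0<\tau\le1$,

$$|S_\tau B(0,a)|_H\le k_1(\tau),\qquad |S_\tau(B(x,a)-B(x',a))|_H\le k_1(\tau)|x-x'|_H,$$

$$\|S_\tau\Sigma(0,a)\|_H\le k_2(\tau),\qquad \|S_\tau(\Sigma(x,a)-\Sigma(x',a))\|_H\le k_2(\tau)|x-x'|_H.$$

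**(M2)** There are finite-rank orthogonal projections $\Pi_m\uparrow I$ in $H$ such that, for each $\tau>0$ and $x\in H$,

$$\sup_a\big(|(I-\Pi_m)S_\tau B(x,a)|_H+\|(I-\Pi_m)S_\tau\Sigma(x,a)\|_H\big)\to0 .$$

**(M3)** The cost $\ell$ satisfies (H4) with $Y=H$, and $g$ is quadratically continuous on $H$.

Condition (M2) follows from (M1) if $U$ is compact. It also follows if $S_\tau$ is compact for $\tau>0$, by writing $S_\tau=S_{\tau/2}S_{\tau/2}$.

For large $\lambda$, let $E$ be the space of $x\in H_{-1}$ such that $S_\tau x\in H$ for all $\tau>0$ and

$$|x|^2:=\int_0^\infty e^{-\lambda\tau}|S_\tau x|_H^2\,d\tau<\infty .$$

**Theorem B.** *Assume (M1)–(M3), and fix $\lambda$ sufficiently large. Then $H$ is dense in $E$, and (1.1) is an instance of (2.2) satisfying (H1)–(H4), with $Y=H$, $Cx=x$, $b=B$ and $\sigma=\Sigma$.*

*(i) There is a solution $V\in C([0,T)\times E)$, of quadratic growth on $[0,r]\times E$ for each $r<T$, such that*

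$$\lim_{t\uparrow T}\ \sup_{x\in H}\frac{|V(t,x)-g(S_{T-t}x)|}{1+|x|_H^2}=0 .$$

*In the Bellman case, its restriction to $[0,T)\times H$ is the value function of (1.1).*

*(ii) Let $u$ be a subsolution of quadratic growth on $(0,r]\times E$ for each $r<T$. If, for some $p\ge2$,*

$$\limsup_{t\uparrow T}\ \sup_{x\in H}\frac{u(t,x)-g(S_{T-t}x)}{1+|x|_H^p}\le0,$$

*then $u\le V$. The symmetric statement holds for supersolutions. In particular, the solution in (i) is unique.*

## 3. A characterization by barriers

**Lemma 3.1.** *Let $Z\subset[0,T]\times E$ be closed and nonempty. Let $f:Z\to\mathbb R$ be upper semicontinuous and bounded above, and let $\delta>0$. There are $(\bar t,\bar x)\in Z$ and $z\in E$ such that $f(\bar t,\bar x)\ge\sup f-\delta$, and $f-\delta\rho_{\bar t,z}$ attains its maximum over $Z\cap\{t\ge\bar t\}$ at $(\bar t,\bar x)$.*

*Proof.* Put $\delta_i=2^{-i-1}\delta$, $f_0=f$ and $Z_0=Z$. Choose inductively $(t_i,x_i)\in Z_i$ with
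$$m_i:=f_i(t_i,x_i)\ge\sup_{Z_i}f_i-4^{-i}\delta,$$
and set

$$f_{i+1}=f_i-\delta_i\rho_{t_i,x_i},\qquad Z_{i+1}=\{(t,x)\in Z_i:\ t\ge t_i,\ f_{i+1}(t,x)\ge m_i\}.$$

The set $Z_{i+1}$ is closed and contains $(t_i,x_i)$, and $\rho_{t_i,x_i}\le2^{1-i}$ on it. The sequences $t_i$ and $m_i$ increase to limits $\bar t$ and $m$. For $j>i$, the point $x_j$ is within $K2^{-i/2}$ of $S_{t_j-t_i}x_i$, which converges as $j\to\infty$. Hence $x_j$ converges to some $\bar x$, and $(\bar t,\bar x)\in\bigcap Z_i$.

On $Z\cap\{t\ge\bar t\}$, let $f_\infty=\lim f_i$. Then $f_\infty(\bar t,\bar x)\ge m\ge\sup f-\delta$. Also $f_\infty\le m$ everywhere on this set. On $\bigcap Z_i$ this follows from $f_i\le m_i+4^{-i}\delta$, and on $Z_i\setminus Z_{i+1}$ from $f_{i+1}<m_i$.

Finally, put $z_i=S_{\bar t-t_i}x_i$ and $z=\delta^{-1}\sum\delta_iz_i$. Expanding the squares gives

$$f-\delta\rho_{\bar t,z}=f_\infty+\sum_i\delta_ie^{-\lambda t}|S_{t-\bar t}(z_i-z)|^2 .$$

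The last sum is nonincreasing in $t$, so both terms on the right are maximal at $(\bar t,\bar x)$. ∎

A *barrier* on $Q$ is a test function with $\mathcal G\phi\le-\theta(1+|Cx|^2)$ on $Q_A$, for some $\theta>0$.

**Lemma 3.2.** *Let $u$ be upper semicontinuous and bounded on cylinders. It is a subsolution if and only if*

$$(u-\phi)(t_0,x_0)\le\sup_{\partial Q}(u-\phi)\tag{3.1}$$

*for every cylinder $Q$, with base point $(t_0,x_0)$, and every barrier $\phi$ on $Q$. Consequently, subsolutions are stable under uniform convergence on cylinders.*

*Proof.* Suppose (3.1) fails. For small $\delta$, Lemma 3.1 applied to $u-\phi$ on $Q$ gives a point outside $\partial Q$. A small cylinder based at that point lies in $Q$. If $\delta$ is small enough, then $\mathcal G\phi+\delta\Gamma\le-\theta/2$ on $Q_A$. So $u$ is not a subsolution.

Conversely, suppose the definition fails for $\phi,\delta,z$. After shrinking $Q$, we have $\mathcal G\phi+\delta\Gamma\le-\theta<0$ on $Q_A$. Choose $x'\in D(A)$ with $|x'-x_0|^2<\min\{\varrho^2/4,\,t_1-t_0\}$, and put
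$$\chi=|x-x'|^2+t-t_0 .$$
Then $\inf_{\partial Q}\chi>\chi(t_0,x_0)$. By (H1) and (2.1), applied with $p=|C(x-x')|$, we have $\mathcal L^a\chi\le K-\frac\nu2|Cx|^2$ on $Q_A$.

Fix $\eta>0$ with $\eta K<\theta$. By (2.7), the function $\phi+\delta\rho_{t_0,z'}+\eta\chi$ is a barrier for every $z'\in D(A)$. As $z'\to z$, we have $\rho_{t_0,z'}\to\rho_{t_0,z}$ uniformly on $Q$. Hence this barrier violates (3.1) when $z'$ is close to $z$. ∎

## 4. Finite-dimensional models

### 4.1. Classical facts

Consider a controlled equation $d\xi=\beta(\xi,a)\,dt+\varsigma(\xi,a)\,dW$ in $\mathbb R^n$. Assume its coefficients are continuous, and are Lipschitz and of linear growth in $\xi$, uniformly in $a$. Let $L^a$ be its generator, including $\partial_t$. Let $l(\xi,a)$ be continuous. Assume that, uniformly in $a$, it has quadratic growth and is uniformly continuous on bounded sets.

We use the following classical facts about $\inf_{a_1}\sup_{a_2}\{L^aw+l\}=0$.

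**(F)** Comparison holds between semicontinuous viscosity sub- and supersolutions of quadratic growth. Continuous terminal data of quadratic growth give a unique continuous solution of quadratic growth. If $\inf\sup$ is replaced by $\inf_a$ or by $\sup_a$, this solution is the value function of the corresponding control problem. The Isaacs solution lies between these two value functions.

See [FGS, Theorems 3.50 and 3.66], with state space $\mathbb R^n$ and zero generator. Existence for the Isaacs equation follows by Perron's method [CIL] between the two value functions.

For a continuous solution, the viscosity inequalities also hold at extrema taken only over $\{t\ge t_0\}$. To see this, make the extremum strict and penalize by $\varepsilon/(t-t_0)$.

**Lemma 4.1.** *Let $w$ be a subsolution for one such system and $w'$ a supersolution for another, possibly of different dimension. Assume both have quadratic growth, are semicontinuous up to time $T$, and have continuous terminal values. Drive the two systems by the same noise and control. Then*

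$$w(s,\xi)-w'(s,\xi')\le\sup_a\mathbb E\Big[\int_s^T\big(l(\xi_t,a_t)-l'(\xi'_t,a_t)\big)dt+w(T,\xi_T)-w'(T,\xi'_T)\Big].$$

*Proof.* Suppose $w(t,\xi)-w'(t,\xi')-\Psi(t,\xi,\xi')$ has a local maximum. The parabolic theorem on sums [CIL, Theorem 8.3] gives a limiting superjet $(q,D_\xi\Psi,N)$ of $w$ and a limiting subjet $(q',-D_{\xi'}\Psi,N')$ of $w'$, with

$$q-q'=\Psi_t,\qquad \operatorname{diag}(N,-N')\le D^2\Psi+\varepsilon(D^2\Psi)^2 .$$

Subtract the two viscosity inequalities. A difference of two $\inf\sup$ expressions is at most the supremum of the differences. Letting $\varepsilon\to0$, we find that $w-w'$ is a subsolution of the $\sup_a$ equation for the joint system, with running cost $l-l'$. Now apply (F). ∎

### 4.2. Models

A *model* $\mathfrak m$ is a system $(\beta,\varsigma)$ as above, together with a linear map $J:\mathbb R^n\to D(A^2)$. Write $L^a_{\mathfrak m}$ for its generator, and set

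$$\mathcal G_{\mathfrak m}\psi=\inf_{a_1}\sup_{a_2}\{L^a_{\mathfrak m}\psi+\ell(CJ\xi,a)\}.$$

The *defect* of the model is the Lipschitz function

$$d(\xi)=\sup_a\Big(|J\beta(\xi,a)-AJ\xi-b(CJ\xi,a)|_F+\|J\varsigma(\xi,a)-\sigma(CJ\xi,a)\|\Big).$$

For the model started at $(s,\xi)$, put $\Delta_{\mathfrak m}(s,\xi;a)=\mathbb E\int_s^Td(\xi_t)^2dt$. The process $J\xi_t$ is the state for the regular data $(J\xi,\,J\beta-AJ\xi_t,\,J\varsigma)$. So (2.5) gives, with $K$ independent of the model,

$$\sup_t\mathbb E|X_t-J\xi_t|^2+\mathbb E\int_s^T|y_t-CJ\xi_t|^2dt\le K\big(|x-J\xi|^2+\Delta_{\mathfrak m}(s,\xi;a)\big).\tag{4.1}$$

A sequence of pairs $(\mathfrak m,\xi)$ is *approximating for* $(s,x)$ if $|x-J\xi|^2+\sup_a\Delta_{\mathfrak m}(s,\xi;a)\to0$ along it.

**Lemma 4.2.** *For every $(s,x)$ there is an approximating sequence, and $\mathcal M(s,x,T)$ is compact.*

*Proof.* Choose increasing finite-dimensional spaces $E_m\subset D(A^2)$ with dense union in $E$. Let $P_m$ and $P'_m$ be the orthogonal projections onto $E_m$ in $E$ and in $F$, respectively. Put

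$$e_m(y)=\sup_a\big(|(I-P'_m)b(y,a)|_F+\|(I-P_m)\sigma(y,a)\|\big).$$

These functions are $2$-Lipschitz and tend to zero pointwise by (H3).

Fix $m$ and $\eta>0$. The map $\tau\mapsto S_\tau|_{E_m}$ is $C^1$ into $\mathcal L(E_m,D(A))$. Its Bernstein polynomials on $[0,T]$ map $E_m$ into $D(A^2)$ and converge in $C^1$. So one of them, $p$, satisfies

$$p(0)=I,\qquad |p(\tau)-S_\tau|_{\mathcal L(E_m,D(A))}\le\eta,\qquad |Ap(\tau)-p'(\tau)|_{\mathcal L(E_m,E)}\le\eta\qquad(0\le\tau\le T).\tag{4.2}$$

*Step 1: compactness.* Call a family of square-integrable Hilbert-valued functions *tight* if, for each $\varepsilon>0$, there is one finite set whose distance from each member has $L^2$ norm at most $\varepsilon$. Uniform $L^2$ limits of tight families are tight. A family that is bounded in $L^4$ and takes values in a fixed finite-dimensional space is tight.

Let $(y'^a)$ be a tight family of progressive processes, indexed by the controls. We claim that the outputs and terminal states of the data $(x,b(y'^a,a),\sigma(y'^a,a))$ are tight.

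First replace $y'^a$ by a nearest point in a suitable finite set. Then apply $P_m,P'_m,P_m$ to the three data, with $m$ large. This changes the data arbitrarily little, uniformly in $a$, and makes them bounded and $E_m$-valued. Next replace $S$ by $p$ in (2.3). By (4.2), this changes $X_t$ arbitrarily little in $L^2(\Omega;D(A))$, uniformly in $t$ and $a$. The resulting processes take values in a fixed finite-dimensional subspace of $D(A)$ and have bounded fourth moments. This proves the claim.

The Picard iterates started from zero converge uniformly in $a$. Hence the outputs $y^a$ of (2.2) are tight, and by the claim so are the states $X^a_T$. The laws of $X^a_T$ are therefore totally bounded in the complete Wasserstein space, so $\mathcal M(s,x,T)$ is compact. Tightness of $y^a$ also gives

$$\omega_m:=|x-P_mx|^2+\sup_a\mathbb E\int_s^Te_m(y^a_t)^2dt\longrightarrow0 .$$

*Step 2: the model.* Let $\mathbb R^n$ be the span of the $D(A^2)$-valued polynomials $p^{(j)}(\cdot)v$, for $v\in E_m$ and $j\ge0$. Define

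$$M\xi=\xi',\qquad J\xi=\xi(0),\qquad \Lambda v=p(\cdot)v,\qquad R=AJ-JM .$$

Then $J\Lambda=I$ on $E_m$, and $Re^{\tau M}\Lambda=Ap(\tau)-p'(\tau)$. Take

$$\beta(\xi,a)=M\xi+\Lambda P'_mb(CJ\xi,a),\qquad \varsigma(\xi,a)=\Lambda P_m\sigma(CJ\xi,a),\qquad \xi_s=\Lambda P_mx .$$

Fix a control and put $\mathcal E=\mathbb E\int_s^T|y_t-CJ\xi_t|^2dt<\infty$. Variation of constants, (4.2) and (2.6) give

$$\mathbb E\int_s^T|R\xi_t|_F^2\,dt\le K_m\eta^2(1+|x|^2+\mathcal E),$$

where $K_m$ does not depend on $p$ or on the control.

The data of $J\xi_t$ are $(P_mx,\ P'_mb(CJ\xi_t,a_t)-R\xi_t,\ P_m\sigma(CJ\xi_t,a_t))$. The projections are contractions, so (2.5) applies with $e=e_m(y_t)+|R\xi_t|_F$. It gives

$$\mathcal E\le K\omega_m+KK_m\eta^2(1+|x|^2+\mathcal E).$$

Choose $m$ large and then $\eta$ small. Both $\mathcal E$ and $\mathbb E\int|R\xi_t|_F^2dt$ are then small, uniformly in the control. Since

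$$d(\xi_t)\le|R\xi_t|_F+e_m(y_t)+2|y_t-CJ\xi_t|,$$

the quantity $\sup_a\Delta_{\mathfrak m}$ is small as well. ∎

## 5. Comparison

Let $u$ be as in Theorem A(i), with $|u|\le K_0(1+|x|^2)$. Fix $\varepsilon>0$, and let $K_\varepsilon$ be the constant from (H4). Take

$$\kappa\ge\max\{2K_0+1,\ (K_\varepsilon+1)/\nu\},\qquad \kappa_t=\kappa e^{\lambda(T-t)}.$$

For any model, define

$$\hat u(t,\xi)=\sup_{x\in E}\{u(t,x)-\kappa_t|x-J\xi|^2\},\qquad \pi(\xi)=\varepsilon(1+|CJ\xi|^2)+K_*\kappa e^{\lambda T}d(\xi)^2 .$$

Let $\hat u^*$ be the upper semicontinuous envelope of $\hat u$ on $(0,T]\times\mathbb R^n$.

**Proposition 5.1.** *The function $\hat u^*$ has quadratic growth and is a viscosity subsolution of $\mathcal G_{\mathfrak m}w+\pi=0$. Moreover, $\hat u^*(T,\cdot)=\hat u(T,\cdot)$.*

*Proof.* We have $|\hat u|\le K_0(1+2|J\xi|^2)$. The function $\hat u(t,\cdot)+\kappa_t|J\cdot|^2$ is a supremum of affine functions, hence convex. So $\hat u$ is locally Lipschitz in $\xi$, uniformly in $t$, and the envelope can be taken in $t$ alone. It follows that $\hat u^*(t,\cdot)+\kappa_t|J\cdot|^2$ is also convex and continuous.

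We prove the following claim.

> Let $\psi$ be smooth, and let $\hat u^*-\psi$ have a local maximum, relative to $(0,T]\times\mathbb R^n$, at $(t_0,\xi_0)$. If $t_0=T$, assume also that $\hat u^*(T,\xi_0)>\hat u(T,\xi_0)$. Then $\mathcal G_{\mathfrak m}\psi(t_0,\xi_0)+\pi(\xi_0)\ge0$.

*Step 1: lifting the test function.* Normalize the maximum to be zero. By convexity, $D^2\psi(t_0,\xi_0)+2\kappa_{t_0}J^*J\ge0$. Replace $\psi$ by its second-order Taylor polynomial plus $\iota(|t-t_0|^2+|\xi-\xi_0|^2)$. It suffices to prove the claim for this function and then let $\iota\downarrow0$.

We may thus assume that $N=D^2_\xi\psi$ is constant and that the maximum is strict on $I_0\times\overline B(\xi_0,\varrho)$. Here $I_0$ is a compact interval and a neighbourhood of $t_0$ in $(0,T]$. We may also assume that $N+2\kappa_tJ^*J\ge2\alpha I$ on $I_0$, for some $\alpha>0$.

For $t\in I_0$, put

$$\Phi(t,x,\xi)=\kappa_t|x-J\xi|^2+\psi(t,\xi),\qquad \phi(t,x)=\min_{\xi\in\mathbb R^n}\Phi(t,x,\xi).$$

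The minimizer $\zeta=\zeta(t,x)$ is unique, smooth, and affine in $x$. Write $h=x-J\zeta$, and evaluate derivatives of $\psi$ at $(t,\zeta)$. Then

$$D\psi=2\kappa_tJ^*h,\qquad D\phi=2\kappa_th,\qquad \phi_t=\psi_t-\lambda\kappa_t|h|^2 .$$

Adding the two inequalities $\phi(t,x\pm p)\le\Phi(t,x\pm p,\zeta\pm q)$ gives

$$\langle D^2\phi\,p,p\rangle\le2\kappa_t|p-Jq|^2+\langle Nq,q\rangle\qquad(p\in E,\ q\in\mathbb R^n).\tag{5.1}$$

If $x\in D(A)$, then $h\in D(A)$, and $|Ch|\le|Cx|+K$ on bounded sets. Hence $\phi$ is a test function on every cylinder in $I_0\times E$.

*Step 2: comparing the generators.* Let $x\in D(A)$. Apply (5.1) with $p=\sigma(Cx,a)v_i$ and $q=\varsigma(\zeta,a)v_i$, and sum over an orthonormal basis $(v_i)$ of $\Xi$. Then use (H1) and (2.1). This gives

$$\begin{aligned}\mathcal L^a\phi(t,x)-L^a_{\mathfrak m}\psi(t,\zeta)&\le\kappa_t\Big[-\lambda|h|^2+2\langle Ah,h\rangle+2\langle AJ\zeta+b(Cx,a)-J\beta(\zeta,a),h\rangle\\&\qquad\quad+\|\sigma(Cx,a)-J\varsigma(\zeta,a)\|^2\Big]\\&\le\kappa_t\big[-\nu|Ch|^2+K_*d(\zeta)^2\big].\end{aligned}$$

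Also $\ell(Cx,a)-\ell(CJ\zeta,a)\le\varepsilon(1+|CJ\zeta|^2)+K_\varepsilon|Ch|^2$. By the choice of $\kappa$,

$$\mathcal G\phi(t,x)\le\mathcal G_{\mathfrak m}\psi(t,\zeta)+\pi(\zeta)-|Ch|^2.\tag{5.2}$$

*Step 3: finding contact points.* Let $Z=\{(t,x)\in I_0\times E:|\zeta(t,x)-\xi_0|\le\varrho\}$, a closed set. On $Z$,

$$(u-\phi)(t,x)\le(\hat u-\psi)(t,\zeta(t,x))\le0.\tag{5.3}$$

We show that $\sup_Z(u-\phi)=0$. Choose $(t_k,\xi_k)\to(t_0,\xi_0)$ and $x_k\in E$ such that $q_k(\xi_k)\to0$, where
$$q_k=u(t_k,x_k)-\Phi(t_k,x_k,\cdot).$$
The concave quadratic $q_k$ is nonpositive on $\overline B(\xi_0,\varrho)$ and is maximal at $\zeta_k=\zeta(t_k,x_k)$. Put $r_k=|\zeta_k-\xi_k|$. Move from $\xi_k$ towards $\zeta_k$ by the distance $\min\{r_k,\varrho/2\}$. For large $k$ this stays in the ball, and it increases $q_k$ by at least $\alpha r_k\min\{r_k,\varrho/2\}$. Hence $r_k\to0$. So $(t_k,x_k)\in Z$ eventually, and $(u-\phi)(t_k,x_k)\ge q_k(\xi_k)\to0$.

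Apply Lemma 3.1 to $u-\phi$ on $Z$, and call the resulting point $(t_\delta,x_\delta)$. By (5.3) and strictness of the maximum,
$$(t_\delta,\zeta(t_\delta,x_\delta))\to(t_0,\xi_0)\qquad\text{as }\delta\to0 .$$
For small $\delta$ we have $t_\delta<\max I_0$. This is clear if $t_0<T$. If $t_0=T$, it holds because $(\hat u-\psi)(T,\cdot)$ is continuous and negative at $\xi_0$. Therefore $Z$ contains a cylinder based at $(t_\delta,x_\delta)$.

Since $u$ is a subsolution, there are points $(t,x)$ arbitrarily close to $(t_\delta,x_\delta)$, with $x\in D(A)$, at which $\mathcal G\phi+\delta\Gamma(Cx)\ge-\delta$. At these points (5.2) gives

$$-\delta\le\mathcal G_{\mathfrak m}\psi(t,\zeta)+\pi(\zeta)-|Ch|^2+K\delta\big(1+|Ch|^2+|CJ\zeta|^2\big).$$

For $K\delta\le1$ the terms in $|Ch|^2$ can be dropped. Letting $\delta\to0$ proves the claim, and hence the subsolution property.

*Step 4: the terminal value.* Suppose $\hat u^*(T,\xi_1)>\hat u(T,\xi_1)$. By continuity, this inequality holds on a closed ball $\overline B$ centred at $\xi_1$. Maximize $\hat u^*-\psi$ over $[T/2,T]\times\overline B$, where
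$$\psi=N_1|\xi-\xi_1|^2+N_2(T-t).$$
If $N_1$ is large and $N_2\ge N_1$, the maximum point has $t>T/2$ and $\xi$ in the open ball. The claim then gives $0\le-N_2+K(N_1)$, which is false for large $N_2$. ∎

**Proof of Theorem A(i).** The symmetric version of Proposition 5.1 turns the inf-convolution of $v$ into a supersolution of $\mathcal G_{\mathfrak m}w-\pi=0$. For $z\in E$, put

$$w_\kappa(z)=\sup_x\{u(T,x)-\kappa|x-z|^2\}-\inf_x\{v(T,x)+\kappa|x-z|^2\}.$$

This function is semiconvex and has quadratic growth, so it is quadratically continuous. As $\kappa\to\infty$, it decreases to $(u-v)(T,\cdot)$.

Apply Lemma 4.1 to two copies of one model, both started at $(s,\xi)$. The two trajectories coincide, so

$$(u-v)(s,x)\le2\kappa_s|x-J\xi|^2+\sup_a\mathbb E\Big[2\int_s^T\pi(\xi_t)\,dt+w_\kappa(J\xi_T)\Big].$$

Keep $\varepsilon$ and $\kappa$ fixed, and pass to the limit along an approximating sequence. By (4.1) and (2.6),

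$$(u-v)(s,x)\le K\varepsilon(1+|x|^2)+\max_{\mu\in\mathcal M(s,x,T)}\int w_\kappa\,d\mu,$$

where $K$ is independent of $\varepsilon$ and $\kappa$. The maps $\mu\mapsto\int w_\kappa\,d\mu$ are continuous on a compact set and decrease in $\kappa$. Their maxima therefore converge to the maximum of their limit. Let $\kappa\to\infty$ and then $\varepsilon\to0$ to obtain (2.8). ∎

## 6. Existence and consistency

**Proof of Theorem A(ii).** Uniqueness follows from (i).

*Construction.* Let $\mathcal I_{\mathfrak m}(s,\xi;a)$ be the expected cost in a model, with running cost $\ell(CJ\xi_t,a_t)$ and terminal cost $g(J\xi_T)$. By (4.1) and (2.6), for each $\varepsilon>0$ there is $N_\varepsilon$, independent of the model and the control, such that

$$|\mathcal I(s,x;a)-\mathcal I_{\mathfrak m}(s,\xi;a)|\le r_\varepsilon+N_\varepsilon\Delta_{\mathfrak m}(s,\xi;a),\qquad r_\varepsilon:=\varepsilon(1+|x|^2)+N_\varepsilon|x-J\xi|^2.\tag{6.1}$$

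For $c\in\mathbb R$, let $V^c_{\mathfrak m}$ solve $\mathcal G_{\mathfrak m}w+c\,d^2=0$ with terminal value $g\circ J$. Lemma 4.1 gives

$$V^c_{\mathfrak m}(s,\xi)-V^{c'}_{\mathfrak m'}(s,\xi')\le\sup_a\big[\mathcal I_{\mathfrak m}+c\Delta_{\mathfrak m}-\mathcal I_{\mathfrak m'}-c'\Delta_{\mathfrak m'}\big].\tag{6.2}$$

Along an approximating sequence for $(s,x)$, we have $\mathcal I_{\mathfrak m}+c\Delta_{\mathfrak m}\to\mathcal I$ uniformly in $a$, by (6.1). Hence $V^c_{\mathfrak m}(s,\xi)$ converges to a limit $V(s,x)$, which depends neither on $c$ nor on the sequence.

By (F), $\inf_a\mathcal I\le V\le\sup_a\mathcal I$, and $V=\inf_a\mathcal I$ in the Bellman case. In particular, $V$ has quadratic growth and $V(T,\cdot)=g$.

Now pass to the limit in just one of the two models in (6.2). For $c\ge N_\varepsilon$, and for all $\mathfrak m,s,x,\xi$, we obtain

$$V^{-c}_{\mathfrak m}(s,\xi)-r_\varepsilon\le V(s,x)\le V^{c}_{\mathfrak m}(s,\xi)+r_\varepsilon.\tag{6.3}$$

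Both bounds are continuous in $(s,x)$. At any given point, both can be made arbitrarily close to $V$. So $V$ is continuous.

*The equation.* Let $\phi$ be a test function on a cylinder $Q$. For a model, let $O$ and $\partial O$ be the preimages of $Q$ and $\partial Q$ under $(t,\xi)\mapsto(t,J\xi)$. Put $\psi(t,\xi)=\phi(t,J\xi)$. The definitions of test function and defect give, for every $\theta>0$,

$$|L^a_{\mathfrak m}\psi(t,\xi)-\mathcal L^a\phi(t,J\xi)|\le K(1+|CJ\xi|+d)\,d\le\tfrac\theta2(1+|CJ\xi|^2)+K_\theta d^2\quad\text{on }O.\tag{6.4}$$

The constant $K_\theta$ does not depend on the model.

Suppose $V$ is not a subsolution. By Lemma 3.2 there are a barrier $\phi$, with constant $\theta$, and a number $\alpha>0$ such that

$$(V-\phi)(t_0,x_0)=m+3\alpha,\qquad m:=\sup_{\partial Q}(V-\phi).$$

Choose $\varepsilon$ with $\varepsilon(1+|x|^2)\le\alpha$ on $Q$, and take $c\ge\max\{N_\varepsilon,K_\theta\}$. By (6.3) with $x=J\xi$, the function $V^{-c}_{\mathfrak m}-\psi$ is bounded above on $O$ and is at most $m+\alpha$ on $\partial O$. From an approximating sequence for $(t_0,x_0)$, choose $(\mathfrak m,\xi_0)$ such that $(t_0,\xi_0)\in O$ and
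$$(V^{-c}_{\mathfrak m}-\psi)(t_0,\xi_0)>m+2\alpha .$$

Let $\chi=e^{-\gamma t}(1+|\xi|^2)$, with $\gamma$ so large that $L^a_{\mathfrak m}\chi\le0$ for all $a$. For small $\iota>0$, the function $V^{-c}_{\mathfrak m}-\psi-\iota\chi$ attains its maximum over $O$ at a point outside $\partial O$. At that point, the subsolution inequality and (6.4) give

$$0\le\mathcal G_{\mathfrak m}\psi-c\,d^2\le-\theta/2,$$

a contradiction. The supersolution property follows symmetrically. ∎

**Proposition 6.1 (consistency).** *Let $u$ be a test function on every cylinder.*

*(a) If $\mathcal Gu\ge0$ on $(0,T)\times D(A)$, then $u$ is a subsolution.*

*(b) The converse holds if $Du$ is continuous into both $D(A^*)$ and the dual of $F$.*

*Proof.* (a) Suppose a barrier $\phi$ with constant $\theta$ violates (3.1). Then $\sup_a\mathcal L^a(u-\phi)\ge\theta(1+|Cx|^2)$ on $Q_A$. Put $\psi(t,\xi)=(u-\phi)(t,J\xi)$. Applying (6.4) to $u-\phi$ gives
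$$\sup_aL^a_{\mathfrak m}\psi+K_\theta d^2\ge\theta/2\quad\text{on }O .$$
By (F), the function $\bar\Delta=\sup_a\Delta_{\mathfrak m}\ge0$ solves $\sup_aL^a_{\mathfrak m}\bar\Delta+d^2=0$. Choose the model, $\chi$ and $\iota$ as above, so that $\psi-K_\theta\bar\Delta-\iota\chi$ attains its maximum over $O$ outside $\partial O$. The supersolution inequality for $\bar\Delta$ gives $\sup_aL^a_{\mathfrak m}\psi+K_\theta d^2\le0$ at that point, a contradiction.

(b) Fix $t_0\in(0,T)$ and $x_0\in D(A)$, and put $h=(I-P_m)(x-x_0)$. As $(t,x)\to(t_0,x_0)$ with $x\in D(A)$, we have $Ch=Cx-Cx_0+o(1)$ and $\langle Ax,h\rangle=\langle Ah,h\rangle+o(1)$. Since $h\perp E_m$, inequality (2.1) gives

$$\mathcal L^a|h|^2\le-\nu|Ch|^2+K_*e_m(Cx_0)^2+o(1).$$

For each $\varepsilon>0$, the continuity assumptions give a constant $K'_\varepsilon$, independent of $m$, with

$$\mathcal Gu(t,x)\le\mathcal Gu(t_0,x_0)+\varepsilon+K'_\varepsilon|Ch|^2+o(1).$$

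Use the test function $u+\nu^{-1}K'_\varepsilon|h|^2$, with $\delta=0$. Let $m\to\infty$ and then $\varepsilon\to0$ to get $\mathcal Gu(t_0,x_0)\ge0$. ∎

## 7. Proof of Theorem B

Choose $M_0\ge1$ and $\omega\ge0$ with $|S_t|_{\mathcal L(H)}\le M_0e^{\omega t}$. The bounds in (M1) extend to $\tau>1$ with $k_i(\tau)=M_0e^{\omega(\tau-1)}k_i(1)$. By dominated convergence, for all large $\lambda>2\omega$ the numbers

$$L_1=M_0\int_0^\infty e^{(\omega-\lambda)\tau}k_1(\tau)\,d\tau,\qquad L_2^2=\int_0^\infty e^{-\lambda\tau}k_2(\tau)^2d\tau$$

satisfy $2L_1+L_2^2<1$. Fix such a $\lambda$.

*Step 1: the space $E$ and (H1).* For $\mu>\lambda/2$ and $x\in E$, the integral
$$(\mu-\mathcal A)^{-1}x=\int_0^\infty e^{-\mu\tau}S_\tau x\,d\tau$$
converges in $H$, with norm at most $K|x|$. Hence the inclusions $H\subset E\subset H_{-1}$ are continuous.

The map $x\mapsto S_\cdot x$ embeds $E$ isometrically in $L^2(e^{-\lambda\tau}d\tau;H)$. A Cauchy sequence in $E$ converges in $H_{-1}$, and the orbit of its limit is the $L^2$ limit of its orbits. So $E$ is a separable Hilbert space.

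Under this embedding $S$ acts by translation, so it is a $C_0$-semigroup on $E$. Call its generator $A$. Since $S_tE\subset H$ for $t>0$, the space $H$ is dense in $E$. The resolvent formula shows that $D(A)\subset H$. For $x\in D(A)$, differentiate the identity

$$|S_tx|^2=e^{\lambda t}\Big(|x|^2-\int_0^te^{-\lambda\tau}|S_\tau x|_H^2\,d\tau\Big)$$

at $t=0$. This gives $2\langle Ax,x\rangle+|x|_H^2=\lambda|x|^2$, and (H1) follows.

*Step 2: (H2) and (H3).* For $f\in H_{-1}$ with $S_\tau f\in H$ for all $\tau>0$, put

$$|f|_1=M_0\int_0^\infty e^{(\omega-\lambda)\tau}|S_\tau f|_H\,d\tau .$$

For $f\in E$ and $x\in D(A)$,

$$\langle f,x\rangle=\int_0^\infty e^{-\lambda\tau}\langle S_\tau f,S_\tau x\rangle_H\,d\tau\le|f|_1|x|_H .$$

Thus $|f|_F\le|f|_1$ on $E$. Whenever $|f|_1<\infty$, continuity of translation in $L^1$ gives $|S_\eta f-f|_1\to0$ as $\eta\downarrow0$. Such an $f$ therefore defines the element $\lim S_\eta f$ of $F$, again with $|f|_F\le|f|_1$. In this way $B$ takes values in $F$. Also
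$$\|\Sigma\|^2=\int_0^\infty e^{-\lambda\tau}\|S_\tau\Sigma\|_H^2\,d\tau .$$
Now (M1) gives (H2), with continuity following from dominated convergence.

Fix $x\in H$. By (M2), for each $\tau>0$, both $(S_\eta-I)S_\tau B(x,a)$ and $(S_\eta-I)S_\tau\Sigma(x,a)$ tend to zero as $\eta\downarrow0$, uniformly in $a$. By dominated convergence, $S_\eta B\to B$ in $F$ and $S_\eta\Sigma\to\Sigma$ in $\mathcal L_2(\Xi,E)$, uniformly in $a$. Replacing $S_\eta$ by $\Pi_mS_\eta$ and using (M2) again proves (H3).

*Step 3: the state process.* For $x\in H$, the usual Picard iteration in the norm $\sup_te^{-\gamma t}(\mathbb E|X_t|_H^p)^{1/p}$ gives a unique mild solution of (1.1); see [DZ] for this argument. It also applies to random initial conditions, and yields

$$\mathbb E|X_r|_H^p\le K_p(1+\mathbb E|X_t|_H^p)\qquad(s\le t\le r\le T,\ p\ge2).\tag{7.1}$$

This process solves (2.2). Indeed, state and output coincide for regular data, and hence for all data. The data $(S_\eta x,S_\eta B(X,a),S_\eta\Sigma(X,a))$ are $E$-valued, so their state is given by (2.3) and equals $S_\eta X$. Now let $\eta\downarrow0$.

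Average (7.1), with $p=2$, over $t\in[s,r]$, and use (2.6). We get
$$\mathbb E|X_r|_H^2\le K(1+|x|^2)/(r-s).$$
The norm $|\cdot|_H$, extended by $+\infty$, is lower semicontinuous on $E$, because balls in $H$ are weakly compact. By (2.5), the bound therefore extends to all $x\in E$, and to limits of laws:

$$\int|z|_H^2\,\mu(dz)\le\frac{K(1+|x|^2)}{r-s}\qquad(x\in E,\ \mu\in\mathcal M(s,x,r)).\tag{7.2}$$

In the same way, (7.1) gives

$$\int|z|_H^p\,\mu(dz)\le K_p(1+|x|_H^p)\qquad(x\in H,\ \mu\in\mathcal M(s,x,r)).\tag{7.3}$$

*Step 4: existence.* For $\tau>0$, the operator $S_\tau:E\to H$ is bounded, because $|S_\tau x|_H\le K|S_tx|_H$ for $0<t\le\tau$. Hence, for $r<T$, the function $g_r=g\circ S_{T-r}$ is quadratically continuous on $E$. Let $V^r$ be the solution given by Theorem A with horizon $r$ and terminal value $g_r$. Put $g_T=g$.

For $r<r'\le T$, the mild formula, (M1) and (7.1) give

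$$\mathbb E|S_{T-r'}X_{r'}-S_{T-r}X_r|_H^2\le K\Big[\Big(\int_0^{T-r}k_1\Big)^2+\int_0^{T-r}k_2^2\Big](1+\mathbb E|X_r|_H^2).$$

By (M3), there is therefore a function $\varpi$ with $\varpi(0+)=0$ such that, for every control,

$$\mathbb E\Big[\int_r^{r'}|\ell(X_t,a_t)|\,dt+|g_{r'}(X_{r'})-g_r(X_r)|\Big]\le\varpi(T-r)(1+\mathbb E|X_r|_H^2).\tag{7.4}$$

For $r<r'<T$, the bounds in Theorem A(ii) now give

$$|V^{r'}(r,x)-g_r(x)|\le\varpi(T-r)(1+|x|_H^2)\qquad(x\in H).\tag{7.5}$$

Apply (2.8), with horizon $r$, to $V^{r'}$ and $V^r$ in both orders. By (7.2) and (7.5),

$$|V^{r'}(s,x)-V^r(s,x)|\le K\varpi(T-r)\,\frac{1+|x|^2}{r-s}\qquad(s<r,\ x\in E).$$

So $V^r$ converges, as $r\uparrow T$, to a continuous function $V$ with the stated growth. The convergence is uniform on cylinders, so $V$ is a solution by Lemma 3.2. Letting $r'\uparrow T$ in (7.5) gives the terminal condition.

In the Bellman case, $V^r(s,x)=\inf_a\mathbb E[\int_s^r\ell\,dt+g_r(X_r)]$. For $x\in H$, this converges to the value function of (1.1), by (7.4) with $r'=T$ and (7.1).

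*Step 5: comparison.* Let $u$ be as in (ii). Then
$$(u-V)(r,z)\le o(1)\,(1+|z|_H^p)\qquad\text{as }r\uparrow T,$$
uniformly in $z\in H$. Apply (2.8) with horizon $r$, use (7.3), and let $r\uparrow T$. This gives $u\le V$ on $(0,T)\times H$.

For $x\in E$ and $s<r<T$, every measure in $\mathcal M(s,x,r)$ is concentrated on $H$, by (7.2). One more application of (2.8) gives $u(s,x)\le V(s,x)$. ∎

## 8. Applications

In these examples the coefficients are continuous. Uniformly in the control, they are Lipschitz in the state and bounded at the zero state.

### Rough Volterra equations

Let $0<\mathsf h<1/2$ and $\mathsf k(t)=t^{\mathsf h-1/2}$. Consider the equation in $\mathbb R^d$

$$Z_t=x(t-s)+\int_s^t\mathsf k(t-\tau)\,b_0(Z_\tau,a_\tau)\,d\tau+\int_s^t\mathsf k(t-\tau)\,\sigma_0(Z_\tau,a_\tau)\,dW_\tau .$$

Cut off $\mathsf k$ smoothly beyond $T$; this does not change $Z$. We use a forward-curve lift, as in [GP]. Choose $1-2\mathsf h<\gamma<1$, and let $S$ be the left shift on the space $H$ with norm

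$$|x|_H^2=\int_0^\infty\big(|x(\zeta)|^2+(\zeta\wedge1)^\gamma|x'(\zeta)|^2\big)\,d\zeta .$$

Evaluation at $0$ is continuous because $\gamma<1$. Take $B(x,a)=\mathsf k\,b_0(x(0),a)$ and $\Sigma(x,a)=\mathsf k\,\sigma_0(x(0),a)$. Then $Z_t=X_t(0)$.

For $\tau\le1$ we have $|\mathsf k(\tau+\cdot)|_H^2\le K\tau^{\gamma+2\mathsf h-2}$, which is integrable. So $\mathsf k$ defines an element of $H_{-1}$, and (M1) holds. Condition (M2) holds because, for each $\tau$, the ranges lie in a fixed finite-dimensional space.

Theorem B therefore characterizes the value function for all quadratically continuous costs $\ell_0(Z_t,a_t)$ and $g_0(Z_T)$. The control set is any Polish space, and $\sigma_0$ may be degenerate.

For running costs alone, any kernel $\mathsf k\in L^2(0,T)$ is allowed. Extend it by zero, and use Theorem A with $E=L^2(\mathbb R_+,e^{-\mu\zeta}d\zeta;\mathbb R^d)$, $Ax=x'$ and $Cx=(x(0),x)$. Then (H1) holds with $\lambda=\mu+1$, and $|f|_F\le|f|$. Condition (H2) holds for large $\mu$, because the weighted $L^2$ norm of $\mathsf k$ tends to zero.

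### Semilinear parabolic equations

On a bounded interval, consider

$$\partial_tX=\partial_\zeta^2X+f_0(X,a)+\partial_\zeta f_1(X,a)+\sigma_0(X,a)\dot W,$$

where $\dot W$ is space-time white noise and the Dirichlet boundary values are bounded controls. Take $H=L^2$. The heat kernel bound shows that $S_\tau$ composed with multiplication by $f$ has squared Hilbert–Schmidt norm at most $(8\pi\tau)^{-1/2}|f|_H^2$. So we may take $k_2=K\tau^{-1/4}$. The divergence term and the boundary control contribute $K\tau^{-1/2}$ and $K\tau^{-3/4}$ to $k_1$. The semigroup is compact, so Theorem B applies.

Theorem B also applies, with bounded $k_2$ and on bounded domains of any dimension, to the Nemytskii noise $\sigma_0:\mathbb R\times U\to\mathcal L_2(\Xi,\mathbb R)$ of [SW]. The verification theorem [SW, Theorem 4.2] uses its negative-norm hypothesis only to show that a subsolution lies below the value function. For subsolutions in the present sense, Theorem B(ii) gives this inequality without that hypothesis.

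### Quasilinear equations with gradient noise

On a bounded domain with zero boundary values, consider

$$dX=\operatorname{div}\Psi(\nabla X,a)\,dt+\sigma_0(\nabla X,a)\,dW,$$

with $U$ compact. Suppose $\Psi$ is $L$-Lipschitz and satisfies
$$(\Psi(p,a)-\Psi(q,a))\cdot(p-q)\ge\alpha|p-q|^2 .$$
Suppose $\sigma_0:\mathbb R^d\times U\to\mathcal L_2(\Xi,\mathbb R)$ is $\gamma$-Lipschitz, and assume the usual stochastic parabolicity condition $\gamma^2<2\alpha$.

Take $E=L^2$, $A=\mu\Delta$, $C=\sqrt{2\mu}\,\nabla$ and $\lambda=0$. With $p=y/\sqrt{2\mu}$, put $b(y,a)=\operatorname{div}(\Psi(p,a)-\mu p)$ and $\sigma(y,a)=\sigma_0(p,a)$. Then we may take

$$2L_1+L_2^2=\sqrt{1-\frac{2\alpha}\mu+\frac{L^2}{\mu^2}}+\frac{\gamma^2}{2\mu}=1-\frac{2\alpha-\gamma^2}{2\mu}+O(\mu^{-2}).$$

This is less than $1$ for large $\mu$. Theorem A therefore applies, with the control acting in both the leading coefficient and the noise.
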